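\documentclass{amsart}

\usepackage[colorlinks=true, urlcolor=black, citecolor=black, linkcolor=black]{hyperref}
\usepackage{amssymb}
\usepackage{mathtools}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{xpl}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{rmk*}{\textnormal{\emph{Remark}}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\RJ}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\AL}{\mathfrak{A}}
\DeclareMathOperator{\Hom}{Hom}

\title{Finitely Presented Groupoid Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

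\begin{abstract}
We show that a unital classifiable C*-algebra has a finitely presented twisted \'etale groupoid model precisely when it is computable. Here a presentation consists of finitely many generators, relators and piecewise linear matching rules. The Jiang-Su and Jacelon-Razak algebras have untwisted models of this kind, the former coming from tilings in the plane.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Motivation}

Bice and Starling \cite{BS} extended Exel's tight groupoid \cite{Exel} beyond the ample case in the hope of finding combinatorial models for projectionless C*-algebras, such as the Jiang-Su algebra $\JS$ and the Jacelon-Razak algebra $\RJ$. Every classifiable C*-algebra is now known to have a groupoid model. However, the models for $\JS$ and $\RJ$ are built in infinitely many stages, whereas the groupoid of a finite graph or a set of Wang tiles is determined by finitely many local rules. We ask which classifiable C*-algebras have a model that is finite in this sense.

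A finite set of tiles always gives an ample groupoid and hence many projections. We therefore let the tiles form a compact rational polyhedron, and let the permitted pairs of neighbours form another. This is still a finite amount of combinatorial data. Calling the resulting groupoids `finitely presented', our main result (Theorem \ref{Main}) says that, for unital classifiable $A$,
\begin{gather*}
A\text{ has a finitely presented twisted groupoid model}\\
\Updownarrow\\
A\text{ is computable}.
\end{gather*}
The model can be taken to come from a Cartan subalgebra. It can be taken principal if $A$ is stably finite, and also untwisted if, in addition, $K_0(A)$ is torsion-free. For $\JS$, two commuting generators suffice. We obtain a model for $\RJ$ too (Theorem \ref{ZW}).

\begin{rmk*}
It was also suggested in \cite{BS} that strong self-absorption might be visible in a combinatorial model. For our presentations, no algorithm can detect it \textendash\ see Corollary \ref{Undecidable}.
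\end{rmk*}

\subsection*{Outline}

After fixing terminology in \S\ref{Preliminaries}, we define presentations in \S\ref{Presentations} and show that computability is necessary.

The heart of the paper is \S\ref{Clocks}. There we show that any computable twisted groupoid becomes finitely presented once it is multiplied by four `clocks', i.e. computable minimal partial homeomorphisms (Corollary \ref{Higman}). Two clocks reduce the generators and relators to finitely many. The other two replace the computable matching rules by piecewise linear ones, each forcing the other to display the next step of a computation. As a by-product, the product of any two computable infinite minimal systems in Euclidean space is \emph{conjugate} to a $\Z^2$-shift of finite type over a polyhedron (Corollary \ref{SFT}).

In \S\ref{Models} we construct a clock whose C*-algebra is $\JS$, so that multiplying by it leaves classifiable algebras unchanged. We then show that computable Elliott invariants are realised by computable groupoids.

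\subsection*{Background}

Groupoid models for $\JS$ were found by Deeley, Putnam and Strung \cite{DPS}, and for $\JS$ and $\RJ$ by Austin and Mitra \cite{AM}. Li \cite{Li} completed the construction of twisted models for all classifiable algebras. Recently Evington and Sibbel \cite{ES} and Ivanov and Raad \cite{IR} have shown that the models can be made principal and untwisted. The most explicit descriptions of $\JS$ that we know, due to Jacelon and Winter \cite{JW} and Obermeyer and Winter \cite{OW}, use infinitely many generators and relations. The building blocks in \S\ref{Models} are those of Elliott and Thomsen \cite{Elliott}, and the use of permutations and line bundles there follows Li. The point of that section is that the construction can be carried out by an algorithm.

The pattern `computable $=$ finitely presented, given extra room' goes back to Higman \cite{Higman}. In symbolic dynamics it appears in the simulation theorems of Hochman \cite{Hochman}, Aubrun and Sablik \cite{AS} and Durand, Romashchenko and Shen \cite{DRS}. These were extended to products of groups by Barbieri \cite{Barbieri} and to spaces of positive dimension by Barbieri, Carrasco-Vargas and Rojas \cite{BCR}. We borrow the use of Kleene's recursion theorem from \cite{DRS} and the use of products from \cite{Barbieri}. Those theorems realise a system as a factor of (a subaction of) a shift of finite type. This would not do here, since passing to an extension changes the C*-algebra. Our simulation leaves the groupoid exactly as it is.

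\begin{rmk*}
As in \cite{BS}, our generators are open bisections which need not be compact. They need not be relatively compact either, and we do not claim that our models are expansive. So our notion differs from the finitely presented systems of Fried \cite{Fried}. The presentations we obtain are produced by an algorithm and are far too large to print.
\end{rmk*}

\section{Preliminaries}\label{Preliminaries}

\subsection{Computable Spaces}

We give $\R^k$ the supremum norm. A \emph{polyhedron} is a finite union of compact rational polytopes, and \emph{PL} means continuous and piecewise affine with finitely many rational pieces. So any subset of a rational cube defined from non-strict PL inequalities using `and' and `or' is a polyhedron.

A closed subset of a rational cube or the Hilbert cube is \emph{effectively compact} if its complement is a computably enumerable (c.e.) union of basic open sets. We use the following standard facts freely (see e.g. \cite{BCR}). Each holds uniformly in the given algorithms.
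\begin{enumerate}
\item Effectively compact sets are closed under products, intersections, computable images and taking zero sets of computable functions.
\item Emptiness of such a set is a c.e. property. Hence the maximum of a computable function on it can be approximated effectively from above.
\item A function on such a set is computable iff its graph is effectively compact.
\end{enumerate}

\begin{lem}\label{Embedding}
Any effectively compact $X$ with $\dim X\leq3$ embeds computably in $\R^7$.
\end{lem}

\begin{proof}
Choose rational polynomial maps $f_n$ and rationals $0<\varepsilon_n\leq2^{-n}$ so that the closed $\varepsilon_n$-balls about the $f_n$ in $C(X,\R^7)$ are strictly nested and
\[d(x,y)\geq2^{-n}\qquad\Rightarrow\qquad\|f_n(x)-f_n(y)\|>2\varepsilon_n.\]
A choice exists at each step because embeddings are dense, by the Menger-N\"obeling theorem. It can be found by a search, by (2). Then $\lim f_n$ is computable and injective.
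\end{proof}

\subsection{Computable Groupoids}

\begin{center}
\textbf{Our groupoids are second countable, Hausdorff and \'etale.\\ Their unit spaces are compact, except in models of $\RJ$.}
\end{center}

Let $\Sigma$ be a twist over a groupoid $G$ with unit space $X$ (see \cite{Renault}). A \emph{monomial} is a $C_0$-section of the associated line bundle whose open support is a bisection. We write $\E$ for restriction to $X$.

\begin{dfn}
We call $(G,\Sigma)$ \emph{computable} if $X\subseteq\R^k$ is effectively compact and we have monomials $(a_n)$ of norm at most $1$, with supports covering $G$, such that $\E(w)$ is computable uniformly in the words $w$ in the $a_n$, the $a_n^*$ and the coordinate functions $x_i$.
\end{dfn}

Products of computable twisted groupoids are computable. Also, say a monomial $a$ is an effective limit of rational linear combinations of such words, and set
\begin{equation}\label{Ra}
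R_a=\{(x,y):a^*a(x)=aa^*(y)\text{ and }(a^*x_ia)(x)=a^*a(x)\,y_i\text{ for all }i\}.
\end{equation}
Then $R_a$ is effectively compact. It is the union of the graph of the partial homeomorphism induced by $a$ and the product of the zero sets of $a^*a$ and $aa^*$.

\subsection{Computable C*-Algebras}

A unital C*-algebra is \emph{computable} if it has a generating sequence, including $1$, such that the norms of the rational $*$-polynomials in the generators are uniformly computable. We use the following result of Fox \cite{Fox}.

\begin{thm}\label{Fox}
A simple unital C*-algebra is computable if it is universal for a c.e. set of relations $\|f\|\leq r$, with $f$ a rational $*$-polynomial and $r\in\Q$, which includes a bound on each generator.
\end{thm}

By \emph{classifiable} we mean simple, separable, nuclear, $\JS$-stable and satisfying the UCT. The classification theorem \cite{CGSTW} says that unital classifiable algebras are isomorphic as soon as they have isomorphic \emph{invariants}
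\[(K_0(A),[1],K_1(A),T(A),\text{ the pairing of }T(A)\text{ with }K_0(A)).\]
Tensoring with $\JS$ does not change the invariant.

\section{Presentations}\label{Presentations}

\subsection{Tilings}

\begin{dfn}
Let $F$ be the free group on a finite set $S$ of \emph{generators}. A \emph{presentation} $\PP$ consists of
\begin{enumerate}
\item a compact set $\TT\subseteq\R^k$ of \emph{tiles},
\item for each $s\in S\cup S^{-1}$, a continuous \emph{door} $o_s:\TT\rightarrow[0,\infty)$ and a closed \emph{matching rule} $R_s\subseteq\TT\times\TT$, such that
\[(x,y)\in R_s\qquad\Rightarrow\qquad(y,x)\in R_{s^{-1}}\quad\text{and}\quad o_s(x)=o_{s^{-1}}(y),\]
\item finitely many \emph{relators} $(w,\zeta)$, where $w\in F$ and $\zeta:\TT\rightarrow\mathbb{C}$ is continuous.
\end{enumerate}
We call $\PP$ \emph{polyhedral} if these sets are polyhedra and these functions are PL. We call it \emph{computable} if the sets are effectively compact and the functions are computable.
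\end{dfn}

Informally,
\begin{align*}
o_s(x)>0\qquad&\text{represents}\qquad s\text{ is defined at }x,\\
\zeta(x)\neq0\qquad&\text{represents}\qquad w\text{ equals the scalar }\zeta(x)/|\zeta(x)|\text{ at }x.
\end{align*}

A \emph{tiling} is a map $t:D_t\rightarrow\TT$, on a subtree $D_t\ni1$ of the Cayley graph of $F$, such that for all $g\in D_t$ and $s\in S\cup S^{-1}$,
\[\tag{Tiling}o_s(t(g))>0\qquad\Leftrightarrow\qquad sg\in D_t\qquad\Rightarrow\qquad(t(g),t(sg))\in R_s.\]
The set $\Omega_0$ of tilings carries the topology generated by the sets
\begin{equation}\label{Cylinder}
\{t:g\in D_t\text{ and }t(g)\in O\},\qquad\text{for }g\in F\text{ and open }O\subseteq\TT.
\end{equation}
It is Hausdorff, as distinct tilings differ at a common vertex. It is also compact, being a continuous image of the closed set $\widetilde\Omega\subseteq\TT^F$ of arrays which restrict to a tiling on the subtree reached from $1$ through open (i.e. non-zero) doors.

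As in \cite{ELQ}, $F$ acts partially on $\Omega_0$ by moving the root, i.e. $(gt)(k)=t(kg)$ for $g\in D_t$. Say a relator $(w,\zeta)$ is \emph{active} at $t$ if $w\in D_t$ and $\zeta(t(1))\neq0$. This is an open condition, so we have a closed invariant set
\[\Omega=\Omega(\PP)=\{t\in\Omega_0:wgt=gt\text{ whenever }g\in D_t\text{ and }(w,\zeta)\text{ is active at }gt\}.\]

\begin{dfn}
We say $\PP$ \emph{presents} $(G,\Sigma)$ if there is a continuous $\mathbb{T}$-equivariant surjective homomorphism $\mathbb{T}\times(F\ltimes\Omega)\rightarrow\Sigma$, bijective on units, whose kernel is the normal subgroupoid generated by the elements
\[\big(|\zeta(t(1))|/\zeta(t(1)),\,w,\,t\big),\qquad\text{for }(w,\zeta)\text{ active at }t\in\Omega.\]
We call $(G,\Sigma)$ \emph{finitely presented} if it has a polyhedral presentation.
\end{dfn}

\begin{xpl}
With a single tile we get the finitely presented groups. With the tiles $1,\ldots,n$, generators $s_1,\ldots,s_n$ and no relators we get the Cuntz groupoid, taking $o_{s_i}=1$, $o_{s_i^{-1}}=1_{\{i\}}$ and $R_{s_i}=\TT\times\{i\}$. With finitely many tiles, two generators and their commutator we get the transformation groupoids of Wang tilings.
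\end{xpl}

The \emph{product} $\PP_1\times\PP_2$ has tiles $\TT_1\times\TT_2$ and the generators and relators of both factors. Each generator leaves the tile of the other factor unchanged, and we add the relators $([s_1,s_2],1)$ for $s_i\in S_i$. These allow any path to be rearranged into a path in $F_1$ followed by one in $F_2$. Thus $\Omega(\PP_1\times\PP_2)=\Omega(\PP_1)\times\Omega(\PP_2)$, and $\PP_1\times\PP_2$ presents the product of the twisted groupoids.

\begin{rmk}
Take $w\in F$, restrict it to a finite intersection of sets \eqref{Cylinder} with $O$ a rational open box, and pass to the image in $G$. These bisections are the analogues of the doubly pointed patches in Kellendonk's tiling semigroups \cite{Kellendonk}. They form a basis closed under products and inverses. By \cite[\S3.4]{BS}, they therefore form a pseudobasic inverse semigroup under compact containment, and $G$ is its tight groupoid.
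\end{rmk}

\subsection{The Associated C*-Algebra}

\begin{prp}\label{Necessity}
If $(G,\Sigma)$ is finitely presented and $C^*_r(G,\Sigma)$ is simple and nuclear then $C^*_r(G,\Sigma)$ is computable.
\end{prp}

\begin{proof}
By nuclearity $G$ is amenable \cite{Takeishi}, so $C^*_r(G,\Sigma)=C^*(G,\Sigma)$.

The full algebra $C^*(F\ltimes\Omega_0)$ is generated by $1$, the coordinates of the root tile and the monomials $a_s(s,t)=o_s(t(1))$. By the Stone-Weierstrass theorem, the rational $*$-polynomials in these which are homogeneous of degree $g\in F$ are dense in the fibre over $g$ of the corresponding Fell bundle. So $C^*(F\ltimes\Omega_0)$ is universal for the relations $\|f\|\leq r$, for homogeneous $f$ and rational $r>\|f\|_\infty$. Each term of $f$ contains the doors along its path as factors. Hence $\|f\|_\infty$ is the maximum of a computable function on the effectively compact set $\widetilde\Omega$, and these relations are c.e.

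Let $a_w$ be the product of the $a_s$ and $a_s^*$ along the reduced word $w$. We claim that $C^*(G,\Sigma)$ is the quotient by the relations
\[a_w|\zeta|=\zeta|a_w|,\qquad\text{for the relators }(w,\zeta).\]
They certainly hold in $C^*(G,\Sigma)$. Conversely, take a representation satisfying them. Then $a_w|\zeta|$ commutes with $C(\Omega_0)$, so the representation factors through restriction to $\Omega$. The relations now say that a function supported on a small bisection around an active relator acts as the corresponding function on the unit space, with the prescribed phase. Taking conjugates and products, the same is true around every element of the kernel of $F\ltimes\Omega\rightarrow G$. By a partition of unity argument, the representation then factors through the surjection $C_c(F\ltimes\Omega)\rightarrow C_c(G,\Sigma)$, proving the claim.

These last relations are effective limits of polynomial ones, so they amount to a c.e. set of norm bounds. Now apply Theorem \ref{Fox}.
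\end{proof}

\section{Clocks}\label{Clocks}

\subsection{Signals}

Given a partial homeomorphism $\varphi$, a \emph{segment} of length $L$ is a sequence $y,\varphi(y),\ldots,\varphi^{L-1}(y)$.

\begin{dfn}
Let $Y\subseteq\R^k$ be non-empty and effectively compact. Let $o^\pm:Y\rightarrow[0,1]$ be computable, with zero sets $Y^\pm$ that are both empty or both non-empty. A homeomorphism $\varphi:Y\setminus Y^+\rightarrow Y\setminus Y^-$ with $o^+=o^-\circ\varphi$ is a \emph{clock} if
\begin{align}
\tag{Computable}&R=\operatorname{graph}(\varphi)\cup(Y^+\times Y^-)\text{ is effectively compact}.\\
\tag{Infinite}\label{Infinite}&\text{Every orbit is infinite}.\\
\tag{Minimal}\label{Minimal}&\text{Each non-empty open set meets all long enough segments}.
\end{align}
\end{dfn}

We identify a clock with its groupoid $H=\Z\ltimes Y$. This is principal and computable. It has a computable presentation with tiles $Y$, one generator $h$, doors $o^\pm$, matching rule $R$ and no relators.

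\begin{lem}\label{Markers}
Given a clock and $L\geq1$, we can compute $\rho:Y\rightarrow[0,1]$ and $\eta:Y\rightarrow\R$ such that $\rho=1$ on $Y^-$ and
\begin{align}
\tag{Sparse}\label{Sparse}\rho(y)>0\quad&\Rightarrow\quad\varphi^i(y)\text{ is defined and }\rho(\varphi^i(y))=0,\text{ for }0<i\leq L.\\
\tag{Height}\label{Height}\rho(\varphi(y))=0\quad&\Rightarrow\quad\eta(\varphi(y))=\eta(y)+1.
\end{align}
\end{lem}

\begin{proof}
Search for a PL function $g$ and an integer $J$ such that $g>1$ on $Y^-$, every $R$-path of $J$ points has a point with $g>1$, and no $R$-path of between $1$ and $L$ steps has $g\geq0$ at both ends. These conditions are c.e.

To see that the search ends, let $Y_0=Y^-$, or a single point if $Y^-=\emptyset$. By \eqref{Infinite} and compactness, $Y_0$ has a neighbourhood $O$ whose first $L$ iterates are defined and miss $O$. Any $g$ with $g>1$ on $Y_0$ and $g<0$ on $Y\setminus O$ then works, by \eqref{Minimal}.

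Now $\rho=\min(g^+,1)$ satisfies \eqref{Sparse}. Following Lindenstrauss \cite{Lindenstrauss}, set
\[\eta(y)=\sum_{j<J}\prod_{i\leq j}(1-\rho(y_{-i})),\]
for any $R$-path ending at $y_0=y$. This does not depend on the path, as $\rho=1$ on $Y^-$. So $\eta$ has an effectively compact graph, and $\eta(\varphi(y))=(1-\rho(\varphi(y)))(1+\eta(y))$.
\end{proof}

We have no control over the recurrence time $J$ above. The point of the next result is that its recurrence times are explicit.

\begin{lem}\label{Signals}
Given a clock, a set of $m$ symbols and an integer $C\geq4m+8$, we can compute $g_\sigma:Y\rightarrow[0,2]$, for all finite strings $\sigma$ of symbols, such that $g_\emptyset=2$ and
\begin{align}
\tag{Nested}\label{Nested}&g_{\sigma e}(y)>0\quad\Rightarrow\quad g_\sigma(y)>1\text{ and }g_{\sigma e'}(y)=0\text{ for }e'\neq e.\\
\tag{Recurrent}\label{Recurrent}&g_\sigma=2\text{ somewhere on every segment of length }C^{|\sigma|}.
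\end{align}
\end{lem}

\begin{proof}
Take $\rho_n$ and $\eta_n$ from Lemma \ref{Markers} with $L=C^n$. Take $m$ disjointly supported piecewise linear functions $\R\rightarrow[0,2]$ of period $2mC^{n-1}$, each equal to $2$ on an interval of length $C^{n-1}$. Compose them with $\eta_n$ to get functions $k_{n,e}$, one for each symbol $e$.

A segment of length $C^n$ has at most one point with $\rho_n>0$. So $\eta_n$ rises in unit steps along a subsegment of length at least $(2m+4)C^{n-1}$. For each $e$, this contains a subsegment of length $C^{n-1}$ on which $k_{n,e}=2$. Thus we may set
\[g_{\sigma e}=\min(k_{|\sigma|+1,e},\,2(g_\sigma-1)^+).\qedhere\]
\end{proof}

We apply this to symbols $I\cup\{*\}$. Strings $\sigma$ over $I$ will be called \emph{nodes}, and we set
\[b_\sigma=g_{\sigma*}/2.\]
The $b_\sigma$ have disjoint supports, and $b_\sigma=1$ somewhere on every segment of length $C^{|\sigma|+1}$.

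\subsection{Finite Generation}

The orbits of a product of two clocks are grids. We can use this to store infinitely many bisections in a single one, by placing them on different lines. A similar device is used to compute the cost of a product of equivalence relations \cite{Gaboriau}.

\begin{prp}\label{Generation}
If $(G,\Sigma)$ is computable and $H$ is a clock then $(G,\Sigma)\times H\times H$ has a computable presentation.
\end{prp}

\begin{proof}
List the functions $b_\sigma$, for any non-empty $I$, as $(\beta_n)$. List all triples of indices as $(n_1(j),n_2(j),n_3(j))$. We take six generators, namely the monomials $h_1$ and $h_2$ given by the doors of the two clocks, and
\[A=\sum_n2^{-n}a_n\otimes\beta_n\otimes1,\qquad A_k=\sum_j2^{-j}a_{n_k(j)}\otimes1\otimes\beta_j\quad(k=1,2,3).\]
The tiles are the units $X\times Y\times Y$. A generator $a$ has doors $a^*a$ and $aa^*$ and the matching rule \eqref{Ra}. The relators are the pairs $(w,\E(w))$, for reduced words $w$ of length at most $4$, where inverses are evaluated as adjoints.

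Each tile is the root of exactly one tiling, which satisfies the relators. The phases of the generators define a continuous homomorphism from $\mathbb{T}\times(F\ltimes\Omega)$ to the twist, which kills the relators. So it suffices to show that the quotient $G'$ of $F\ltimes\Omega$ by the active relators maps bijectively to $G\times H\times H$.

In $G'$, $h_1$ and $h_2$ commute and so generate a copy of $X\times H\times H$. Fix an orbit of $H\times H$ and an arrow $g$ in the support of $a_n$. Then $A$ implements $g$ on each column where $\beta_n>0$, and $A_k$ implements $g$ on each row where $\beta_j>0$ and $n_k(j)=n$. There is at least one line of each kind. At any site of the orbit, define $[g,n]\in G'$ by travelling to such a line, applying the relevant generator and travelling back. By the relators $[A,h_2]$ and $[A_k,h_1]$, it does not matter which site on the line we use. Every row crosses every column, so by the relators $A^{-1}A_k$ it does not matter which line or generator we use either.

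The relator $A_3^{-1}A_1A_2$ now yields
\[[g_1,n_1][g_2,n_2]=[g_1g_2,n_3]\]
whenever these are defined. In particular, $[g,n]$ is a unit when $g$ is, and hence $[g,n]$ does not depend on $n$. These arrows commute with $H\times H$ by definition. We thus have a homomorphic section $G\times H\times H\rightarrow G'$. Its image contains the generators, so it is onto.
\end{proof}

\subsection{Simulation}

\begin{thm}\label{Simulation}
Given a computable presentation $\PP$ and clocks $H_1$ and $H_2$, we can compute a polyhedral presentation $\PP'$ on the same generators as $\PP\times H_1\times H_2$, for which there is an isomorphism of partial actions
\[\Omega(\PP')\cong\Omega(\PP\times H_1\times H_2)\]
preserving the active relators and their phases.
\end{thm}

The idea is to enlarge the tiles of each clock so that they display the configurations of a Turing machine, at ever smaller scales. The machine searches for cubes that the other tiles must avoid. A counter forces the successors of any configuration displayed by one clock to be displayed by the other.

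\begin{proof}
Write $x$, $y_1$ and $y_2$ for tiles of $\PP$, $H_1$ and $H_2$. Appending coordinates and rescaling, we may assume that the doors and relator functions of $\PP$ are given by coordinates of $x$, and that all coordinates lie in $[-1,1]$. Let $N$ be twice the largest number of coordinates of $x$, $y_1$ or $y_2$.

A tile of $\PP'$ will consist of $x$, two tuples
\[p=(y_1,c,l,\nu^-,\nu^+)\qquad\text{and}\qquad q=(y_2,c,l,\nu^-,\nu^+),\]
and some counters. Here $c$ has $N+6$ coordinates and $l$ and $\nu^\pm$ are real. We write $c(p)$, $c(q)$ and so on to distinguish the two copies. All coordinates are confined to $[-2,2]$.

A \emph{test for $p$} is one of the following tuples of coordinates, padded with zeros to length $N$.
\begin{itemize}
\item $x$, or the pair $(x,x')$ on the two sides of a generator of $\PP$.
\item The pair $(y_2,y_2')$ on the two sides of $h_2$.
\item $y_2$ together with one other coordinate of $q$.
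\end{itemize}
The \emph{tests for $q$} are defined symmetrically. Let $I$ consist of the tests and the sign vectors $\{\pm1\}^N$.

\medskip\noindent\emph{The machine.}
Let $M$ be a Turing machine, to be chosen shortly. To each node $\sigma$ we assign a machine configuration, a centre $z_\sigma$ and a radius $\varrho_\sigma$. If $\sigma=e_1\ldots e_n$ consists of sign vectors then the machine is in a special loading state with $\sigma$ to the left of its head, and
\[z_\sigma=\sum_i2^{1-i}e_i,\qquad\varrho_\sigma=2^{-n}.\]
The first test $\tau$ to occur in a node is written on the tape and starts $M$. From then on $\tau$ is also recorded in the state, the centre and radius stay fixed, and each further symbol makes $M$ take one step, or idle if it has halted.

We encode configurations as points $\kappa\in[0,1]^3$ in the usual way \cite{Moore,KCG}. For a large integer $D$, the $j$th state becomes $2j/D$, and each half of the tape becomes a base $D$ expansion with even digits, the blank being $0$. Appending a symbol $e$ then acts on $\kappa$ by a rational affine map on each of finitely many disjoint closed rational boxes, determined by the state and the leading digits. Let $C\geq4|I|+12$ be a multiple of $D$ and, for $|\sigma|=n$, set
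\[\lambda_n=2^{-n},\qquad\delta_n=\lambda_n/(4C^{n+2}),\qquad\gamma_\sigma=(\lambda_n,\delta_n,\lambda_n\kappa_\sigma,z_\sigma,\varrho_\sigma).\]
We name the coordinates of $c$ accordingly as $(\lambda,\delta,\lambda\kappa,z,\varrho)$, and confine $c$ to the cone where $0\leq\lambda\kappa_i\leq\lambda$.

The new value of $\kappa$ and the increments of $z$ and $\varrho$, divided by $\lambda$, extend from the boxes to PL functions of $\kappa\in[0,1]^3$. Multiplying by $\lambda$ gives PL functions on the cone. So we have PL maps $\Phi_e$ with
\[\Phi_e(\gamma_\sigma)=\gamma_{\sigma e}.\]
For nodes of length $n$, all coordinates of $\gamma_\sigma$ are multiples of $\delta_n$. Nodes of other lengths have $\lambda$ at distance at least $\lambda_n/2$ from $\lambda_n$. Thus
\begin{equation}\label{Separated}
\gamma_\sigma\neq\gamma_{\sigma'}\qquad\Rightarrow\qquad\|\gamma_\sigma-\gamma_{\sigma'}\|\geq\delta_{|\sigma|}.
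\end{equation}

\medskip\noindent\emph{The intended tiles.}
On each clock take $g_\sigma$, $b_\sigma$ and $\rho_n$ as in Lemma \ref{Signals} and its proof, and define
\begin{gather*}
c=\gamma_\emptyset+\sum_{\sigma,\,e\in I}\min(g_{\sigma e},1)(\gamma_{\sigma e}-\gamma_\sigma),\qquad l=\sum_\sigma\lambda_{|\sigma|}b_\sigma,\\
\nu^-=\max\Big(o^-,\ \sum_{n\geq0}\lambda_n(1-\rho_{n+2})\Big),\qquad\nu^+=\nu^-\circ\varphi,
\end{gather*}
with $\nu^+=0$ on $Y^+$. The zero set of $\nu^\pm$ is $Y^\pm$. By \eqref{Nested}, the nodes with $g_\sigma(y)>0$ form a chain, along which the sum defining $c(y)$ telescopes. As $\|\gamma_{\sigma'}-\gamma_\sigma\|\leq2\lambda_{|\sigma|}$ whenever $\sigma'$ extends $\sigma$, this sum converges uniformly at a known rate. So all these functions are computable. Moreover,
\begin{equation}\label{AtNode}
b_\sigma(y)>0\qquad\Rightarrow\qquad c(y)=\gamma_\sigma\quad\text{and}\quad l(y)=\lambda_{|\sigma|}b_\sigma(y).
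\end{equation}

Each test $\tau$ now has an effectively compact set $Z_\tau$ of intended values, namely the tile set of $\PP$, a matching rule, or the graph of a coordinate of one of the functions above. Algorithms for the $Z_\tau$ can be computed from $M$. By Kleene's recursion theorem we can therefore choose $M$ so that, for strings $\sigma$ of sign vectors,
\begin{equation}\label{Halts}
M\text{ halts on }\sigma\tau\qquad\Leftrightarrow\qquad\|\xi-z_\sigma\|>3\varrho_\sigma\text{ for all }\xi\in Z_\tau.
\end{equation}

\medskip\noindent\emph{The rules.}
The relators of $\PP'$, and the doors of the generators of $\PP$, are those of $\PP\times H_1\times H_2$. The doors of $h_1^{\pm1}$ are $\nu^\pm(p)$ and those of $h_2^{\pm1}$ are $\nu^\pm(q)$. We require doors to be non-negative and to agree across each edge. We also require the generators of $\PP$ to preserve $p$ and $q$, $h_1$ to preserve $x$ and $q$, and $h_2$ to preserve $x$ and $p$. All the remaining rules are imposed both as stated and with the two clocks interchanged.

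For each test $\tau$ for $p$, let $\kappa^\tau$ encode the halting state which records $\tau$. We require the value $\xi$ of the test to satisfy
\[\tag{Test}\label{Test}l(p)>0\ \text{ and }\ |(\lambda\kappa_1)(p)-\lambda(p)\kappa^\tau|<\lambda(p)/D\quad\Rightarrow\quad\|\xi-z(p)\|\geq3\varrho(p).\]

Next define the \emph{drift} and the \emph{release}
\[d(p)=\min\big((l(p)-\lambda(p)/2)^+,\,\delta(p)\big),\qquad r(q)=12\,(l(q)-\lambda(q)/2)^+.\]
For each $e\in I$, the tile has a \emph{counter} $(u,v)$, thought of as an input and an output. With primes denoting the tile across $h_2$, we require
\begin{gather}
\tag{Bounded}\label{Bounded}0\leq u,v\leq2l(p),\\
\tag{Pass}\label{Pass}u'=\max(v,\,l(p)-\nu^-(q')),\\
\tag{Walls}\label{Walls}|u-l(p)|\leq\nu^-(q)\quad\text{and}\quad v\leq l(p)/2+\nu^+(q).
\end{gather}
We further require that either $l(p)=0$ or one of the following holds.
\begin{align}
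\tag{Match}\label{Match}&v=(u+d(p)-r(q))^+\quad\text{and}\quad c(q)=\Phi_e(c(p)).\\
\tag{Miss}\label{Miss}&v=u+d(p)\quad\text{and}\quad\big(l(q)=0\ \text{ or }\ \|c(q)-\Phi_e(c(p))\|\geq\delta(q)\big).
\end{align}
Finally, each $e\in I$ has a second \emph{seed} counter. It obeys the same rules with $c(p)$ and $l(p)$ replaced by the constants $\gamma_\emptyset$ and $1$.

All these rules are closed PL conditions, so $\PP'$ is polyhedral.

\medskip\noindent\emph{Only the intended tiles occur.}
Take $t\in\Omega(\PP')$. By the commutator relators, $h_1^ih_2^jt$ is defined for $(i,j)$ in a product of two intervals, and its root tile has the form $(x,p_i,q_j,\ldots)$. Say $p$ \emph{displays} $\sigma$ if $c(p)=\gamma_\sigma$ and $l(p)>\lambda(p)/2$. We claim that, for all $e\in I$,
\[\text{some }p_i\text{ displays }\sigma\qquad\Rightarrow\qquad\text{some }q_j\text{ displays }\sigma e.\]
If not, the counter for $e$ satisfies $v=u+d(p_i)$ throughout the $i$th column, and $d(p_i)>0$. By \eqref{Pass} and \eqref{Bounded}, the column is finite. Then \eqref{Walls} gives $u=l(p_i)$ at the bottom and $v\leq l(p_i)/2$ at the top, although the counter only increases. This contradiction proves the claim.

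The seed counters show in the same way that every node of length $1$ is displayed by some $q_j$. By symmetry and induction, every non-empty node is displayed both by some $p_i$ and by some $q_j$.

Now say some test $\tau$ for $p$ has a value $\xi\notin Z_\tau$ at $t$. It has the same value at every $h_1^it$. Take a string $\sigma$ of sign vectors with $\|\xi-z_\sigma\|\leq2\varrho_\sigma$ and $5\varrho_\sigma<\operatorname{dist}(\xi,Z_\tau)$. By \eqref{Halts}, the machine has halted at some node extending $\sigma\tau$. Some $p_i$ displays this node, which violates \eqref{Test}. The tests for $q$ are handled symmetrically.

Thus $p$ and $q$ are the intended functions of $y_1$ and $y_2$. Forgetting the extra coordinates therefore gives a continuous equivariant map
\[\Omega(\PP')\rightarrow\Omega(\PP\times H_1\times H_2),\]
which preserves the trees $D_t$, the active relators and their phases. By compactness, it only remains to show that it is bijective. The intended tiles satisfy \eqref{Test}, by \eqref{AtNode} and \eqref{Halts}. So we must show that each counter can be filled in along each column in exactly one way.

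\medskip\noindent\emph{The counters.}
Write $l=l(p)$ and $d=d(p)$. If $l=0$ then $u=v=0$ is the unique solution. Otherwise $c(p)=\gamma_\sigma$ and $l\leq\lambda_n$, for a node $\sigma$ of some length $n$. This covers the seed counters too. Let $L=C^{n+2}$. If $d>0$ then $l>\lambda_n/2$ and $Ld\leq\lambda_n/4$, so in any case
\[Ld\leq l/2.\]
By \eqref{Separated} and \eqref{AtNode}, at each site the second half of \eqref{Match} or of \eqref{Miss} holds. Both hold only when $l(q)=0$, in which case they prescribe the same $v$. So $u$ determines $v$.

Call a site a \emph{reset} if $b_{\sigma e}(y_2)=1$. There $r(q)=3\lambda_n$, so \eqref{Bounded} and \eqref{Match} force $v=0$. At the bottom of the column, if there is one, \eqref{Walls} forces $u=l$. By \eqref{Recurrent}, any $L$ consecutive sites include a reset. So there is at most one solution, obtained by propagating these values upwards. The propagated values satisfy
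\[0\leq u,v\leq l+Ld\leq3l/2.\]
This gives \eqref{Bounded} and shows that \eqref{Match} does hold at the resets.

For the second half of \eqref{Walls}, we may assume $\nu^+(q)<\lambda_n$, as otherwise it follows from $v\leq3l/2$. Then either $y_2\in Y^+$ or $\rho_{n+2}(\varphi(y_2))>0$. By \eqref{Sparse}, in both cases the $L$ sites ending at $q$ exist and have $\rho_{n+2}=0$. At these sites $\nu^-\geq\lambda_n\geq l$, so \eqref{Pass} reads $u'=v$. One of them is a reset, so in fact
\begin{equation}\label{NearTop}
\nu^+(q)<\lambda_n\qquad\Rightarrow\qquad v\leq Ld\leq l/2.
\end{equation}
The first half of \eqref{Walls} is immediate at the bottom of the column and wherever $\nu^-(q)\geq\lambda_n$. Anywhere else, \eqref{NearTop} applies to the previous site, so \eqref{Pass} gives $l-\nu^-(q)\leq u\leq l$.
\end{proof}

Combining Proposition \ref{Generation} and Theorem \ref{Simulation} gives a Higman theorem for groupoids.

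\begin{cor}\label{Higman}
If $(G,\Sigma)$ is computable and $H$ is a clock then $(G,\Sigma)\times H^4$ is finitely presented.
\end{cor}

\begin{cor}\label{SFT}
Let $\varphi_1$ and $\varphi_2$ be computable minimal homeomorphisms of infinite effectively compact subsets of Euclidean space. Then there are polyhedra $\TT$ and $R_1,R_2\subseteq\TT\times\TT$ such that the product $\Z^2$-action is conjugate to the shift on
\[\{t\in\TT^{\Z^2}:(t_{i,j},t_{i+1,j})\in R_1\text{ and }(t_{i,j},t_{i,j+1})\in R_2\text{ for all }i,j\}.\]
\end{cor}

\begin{proof}
These are clocks with $o^\pm=1$. Let $\PP$ have one tile and no generators, and keep only the tiles of $\PP'$ with $\nu^\pm\geq1$.
\end{proof}

\section{Models}\label{Models}

\subsection{Computable Invariants}

\begin{lem}\label{Invariants}
Let $A$ be a computable unital C*-algebra.
\begin{enumerate}
\item $(K_0(A),[1])$ and $K_1(A)$ are limits of computable sequences $(\Gamma_n,u)$ and $\Gamma_n'$ of finitely generated abelian groups, starting with $(\Z,1)$ and $0$.
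\item If $T(A)\neq\emptyset$ then $T(A)$ is the inverse limit of a computable sequence of finite-dimensional simplices $\Delta_n$ with rational affine maps, starting with a point. Moreover, we can compute rational affine maps $r_n:\Delta_n\rightarrow\Hom(\Gamma_n,\R)$ with $r_n(\cdot)(u)=1$ and
\[r_n(\tau_n)(g)=\tau(g),\qquad\text{for all }\tau=(\tau_n)\in T(A)\text{ and }g\in\Gamma_n.\]
\end{enumerate}
\end{lem}

\begin{proof}\
\begin{itemize}
\item[(1)] Both groups have c.e. presentations, the generators of $K_0(A)$ being the classes of a computable sequence of projections in matrix algebras over $A$ \cite{EGMM}. Take finitely many generators and relations at a time.

\item[(2)] Consider the computable sequence consisting of $1$, the self-adjoint rational polynomials and the sums of the diagonal entries of those projections. Let $V$ be the $\Q$-vector space with this sequence as a formal basis, ordered by strict positivity on $T(A)$. Its image is dense in the continuous affine functions on the simplex $T(A)$, so $V$ is a dimension group with state space $T(A)$. By the Hahn-Banach theorem, $a$ is strictly positive on $T(A)$ iff $b=a+\sum_i(x_i^*x_i-x_ix_i^*)$ is positive and invertible for some rational polynomials $x_i$. This means $\|m-b\|<m$ for some integer $m$, so the positive cone of $V$ is c.e.

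By \cite{EHS}, $V$ is a limit of coordinatewise ordered spaces $\Q^k$ under positive maps preserving order units. So any positive unital $\psi_n:\Q^{k_n}\rightarrow V$ factors as $\psi_{n+1}\circ\pi_n$, where both maps are positive and unital, $\ker\pi_n=\ker\psi_n$, and the $n$th enumerated positive element of $V$ has a positive preimage under $\psi_{n+1}$. Such a factorisation can be found by a search (cf. \cite{EGM}). Starting from $\Q1$, we get a computable sequence with limit $V$. Let $\Delta_n$ be the state space of $\Q^{k_n}$.

Choose a basis of $\Gamma_n\otimes\Q$ consisting of $u$ and some of the generators. Passing to a subsequence of the $\Delta_n$, lift the corresponding elements of $V$ to $\Q^{k_n}$, lifting $1$ to the unit. This defines $r_n$.\qedhere
\end{itemize}
\end{proof}

We realise finitely generated groups by wedges of the spaces $S^2$, $S^1\cup_me^2$, $S^3$ and $S^2\cup_me^3$, which we call \emph{bouquets}. Their reduced cohomology lies in $H^2$ and $H^3$. Each homomorphism between two cyclic summands in the same degree is induced by a pointed map between the corresponding wedge summands. Hence, for bouquets $Q$ and $Q'$,
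\begin{equation}\label{Sums}
\text{every graded map }\widetilde H^*(Q)\rightarrow\widetilde H^*(Q')\text{ is a finite sum }\textstyle\sum_jg_j^*,
\end{equation}
for pointed PL maps $g_j:Q'\rightarrow Q$. As $\dim Q\leq3$, we have $K^0(Q)=\Z\oplus H^2(Q)$ via the rank and $c_1$, and $K^1(Q)=H^3(Q)$. Also, every line bundle on $Q$ is pulled back from the Hopf bundle on $S^2$.

\subsection{Alphabets}

\begin{dfn}
An \emph{alphabet} $\AL$ consists of a bouquet $Q$ and finitely many
\begin{enumerate}
\item \emph{letters}, i.e. non-empty finite sets, one of which is called $a$, and
\item \emph{moves} $\mu:U\rightarrow V$, i.e. finite sets with two partitions $U$ and $V$ into copies of letters.
\end{enumerate}
\end{dfn}

Form a polyhedron $X(\AL)$ from the disjoint union of the letters by attaching each $\mu\times[0,1]$ along $U$ and $V$, and attaching $a\times Q$ at the base point. It is partitioned into \emph{blocks}, namely the letters, the sets $\mu\times\{t\}$ for $0<t<1$, and the sets $a\times\{q\}$. Lying in the same block is an \'etale equivalence relation, which any line bundle $\Lambda$ on $X(\AL)$ twists by $\Hom(\Lambda_y,\Lambda_x)$. The resulting C*-algebra $B$ consists of the continuous fields of operators on the spaces $\bigoplus_{x\in p}\Lambda_x$, for blocks $p$, whose limit at each end of a move is the direct sum of the values at the corresponding letters.

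Let $\partial:\Z^{\text{moves}}\rightarrow\Z^{\text{letters}}$ send $\mu$ to $V-U$. The Mayer-Vietoris sequence yields
\begin{equation}\label{KTheory}
K_0(B)=\ker\partial^*\oplus H^2(Q)\qquad\text{and}\qquad K_1(B)=\operatorname{coker}\partial^*\oplus H^3(Q).
\end{equation}
Here a projection is sent to its ranks at the letters and its Chern class over $Q$.

A \emph{word} $w$ is a finite set partitioned into copies of blocks $p$, called its \emph{parts}. It defines a trace $\mathrm{tr}_w=\sum_p\frac{|p|}{|w|}\mathrm{tr}_p$, where $\mathrm{tr}_p$ is the normalised trace at $p$. The traces $\mathrm{tr}_p$ have closed convex hull $T(B)$. A word can be deformed by \emph{slides}, in which one part travels in $Q$ or along a move, splitting into or merging from letters at the ends.

A \emph{substitution} $f$ from $\AL'$ to $\AL$ makes each block $p$ of $\AL'$ into a word $f(p)$ of $\AL$, in a PL way, subject to the following.
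\begin{enumerate}
\item Along a move $U\rightarrow V$, the word passes from $f(U)$ to $f(V)$ by slides.
\item Over $Q'$, only copies of $a$ in $f(a')$ vary, via pointed maps $g_j:Q'\rightarrow Q$.
\end{enumerate}
This gives a map $X(\AL')\rightarrow X(\AL)$. We let $\Lambda'$ be the pullback of $\Lambda$, except that over $Q'$ we may tensor the $j$th part $p_j$ of $f(a')$ with a line bundle $\Lambda_j$, pulled back from $S^2$ by a pointed map. On the open subgroupoid of pairs in the same part, the twist is still the pullback. So taking direct sums over parts defines a unital homomorphism $B\rightarrow B'$. It acts on $H^3$ by $\sum_jg_j^*$, and sends $(r,c)\in K_0(B)$ to
\begin{equation}\label{KMap}
\Big(r\circ f,\ \sum_jr(p_j)c_1(\Lambda_j)+\sum_jg_j^*c\Big).
\end{equation}

Given a sequence of substitutions, the groupoids of the $\AL_n$ pull back to an increasing sequence of open subgroupoids over $X=\varprojlim X(\AL_n)$. As in \cite{Li}, their union is a principal amenable twisted groupoid with C*-algebra $\varinjlim B_n$. If the sequence is computable then so is this groupoid. Indeed, $X$ embeds computably in $\R^7$ by Lemma \ref{Embedding}. Each stage is covered by monomials made from PL functions and the standard sections of the Hopf bundle, and $\E$ commutes with the connecting maps.

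Give the $X(\AL_n)$ computable metrics making the connecting maps contractive. A \emph{sample} is a word of $\AL_n$ which contains every letter and has $2^{-n}$-dense image in $X(\AL_n)$. We will arrange that
\[\tag{Sampled}\label{Sampled}f(p)\text{ contains a sample, for every block }p\text{ of }\AL_{n+1}.\]
Then any non-empty open subset of $X$ meets every class of the $n$th subgroupoid, for large $n$. So the limit groupoid is minimal and $\varinjlim B_n$ is simple. It is also nuclear and satisfies the UCT, being a limit of subhomogeneous algebras.

\subsection{The Jiang-Su Clock}

\begin{prp}\label{ZClock}
There is a clock $H$ with $C^*(H)\cong\JS$.
\end{prp}

\begin{proof}
Here all blocks will be linearly ordered, all partitions will be into intervals and all copies will preserve order. Each $\AL_n$ has trivial $Q$ and $\Lambda$, two letters $a$ and $b$ of sizes $m$ and $m+1$, and two moves
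\[\mu:ab\rightarrow ba\qquad\text{and}\qquad\nu:a^{m+1}\rightarrow b^m.\]
We start with $m=1$. By \eqref{KTheory}, $K_0(B_n)=\Z[1]$, and $K_1(B_n)=\Z$ is generated by a unitary which winds once over a small interval of $\mu$ and is $1$ elsewhere.

Fix a sample $w$, and choose that interval to miss its parts. For large $m'$, let $f(a')$ and $f(b')$ be the words of the form $wa^ib^j$, with $j<m$, of sizes $m'$ and $m'+1$. Any word can be slid to the form $a^ib^j$ with $j<m$, by sliding its parts to letters, commuting letters and replacing $b^m$ with $a^{m+1}$. This form depends only on the size of the word. We define $f$ along $\mu'$ and $\nu'$ by leaving the initial $w$ alone and sliding the rest through this form. So \eqref{Sampled} holds.

The induced map on $K_1$ is multiplication by the signed number of times that the path for $\mu'$ crosses our interval. The loops
\[a^{m+1}a\rightarrow b^ma\rightarrow ab^m\rightarrow aa^{m+1}\qquad\text{and}\qquad a^{m+1}b\rightarrow b^{m+1}\rightarrow ba^{m+1}\rightarrow a^{m+1}b\]
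cross it $-m$ and $-(m+1)$ times. Both can be reached inside any long run of $a$'s. Inserting these loops and their reverses, we can make the induced map zero.

In all the words that occur, the proportion lying outside copies of $a$ is $O(1/m')$. So for large $m'$ we have $\|\mathrm{tr}_{f(p)}-\mathrm{tr}_a\|<2^{-n}$, for all blocks $p$. Thus $\varinjlim B_n$ has a unique trace and the K-theory of $\mathbb{C}$. It is simple, infinite-dimensional and of nuclear dimension at most $1$, hence $\JS$-stable \cite{Winter}, and so isomorphic to $\JS$.

The limit groupoid is generated by the successor map $\varphi$. The sets $Y^\pm$ of points which are last or first at every stage are non-empty, by compactness. Let $h=\sum_n2^{-n-1}h_n$, where $h_n$ is a $[0,1]$-valued PL monomial whose support is the successor bisection of $\AL_n$. Then $h^*h$, $hh^*$ and \eqref{Ra} provide the computable data required of a clock. The blocks grow, which gives \eqref{Infinite}. Every long segment contains a whole block of a given stage, so \eqref{Sampled} gives \eqref{Minimal}.
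\end{proof}

\subsection{Stably Finite Algebras}

\begin{prp}\label{Finite}
If $A$ is unital and computable with $T(A)\neq\emptyset$ then there is a computable minimal principal amenable twisted groupoid whose C*-algebra is a limit of subhomogeneous algebras and has the invariant of $A$. If $K_0(A)$ is torsion-free then the twist can be taken to be trivial.
\end{prp}

\begin{proof}
Take the data from Lemma \ref{Invariants}. We will pass to a subsequence of the $\Delta_n$ as we go, composing the $r_n$ with the connecting maps, which we omit from the notation. Let $\Gamma_n^*=\Hom(\Gamma_n,\Z)$. Let $Q_n$ be a bouquet whose $H^2$ is the torsion subgroup of $\Gamma_n$ and whose $H^3$ is $\Gamma_n'$.

We construct alphabets $\AL_n$ with these bouquets, and \emph{classes} $[b]\in\Gamma_n^*$ for their letters, such that $|b|=[b](u)$ and
\[\tag{Exact}\label{Exact}0\longrightarrow\Z^{\text{moves}}\overset{\partial}{\longrightarrow}\Z^{\text{letters}}\overset{[\,\cdot\,]}{\longrightarrow}\Gamma_n^*\longrightarrow0\quad\text{is exact}.\]
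Classes then extend additively to words and are invariant under slides. By \eqref{KTheory}, splitting off the torsion of $\Gamma_n$ identifies $K_0(B_n)$ with $\Gamma_n$ and $K_1(B_n)$ with $\Gamma_n'$.

We also require distinct letters $b_v$, for the vertices $v$ of $\Delta_n$, one of which is $a$. Writing $\mathcal{C}$ for the real cone spanned by the classes of all the letters, these must satisfy
\[\tag{Interior}\label{Interior}[b_v]=|b_v|\,r_n(v)\in\operatorname{int}\mathcal{C}.\]
Let $\theta_n:\Delta_n\rightarrow T(B_n)$ be the affine map with $\theta_n(v)=\mathrm{tr}_{b_v}$. It is isometric for the $\ell^1$-metric on $\Delta_n$. Finally, for all vertices $v$ of $\Delta_{n+1}$ and blocks $p$ of $\AL_{n+1}$, we require
\[\tag{Traces}\label{Traces}\|\mathrm{tr}_{f(b_v)}-\theta_n(v)\|<2^{-n}\qquad\text{and}\qquad\operatorname{dist}(\mathrm{tr}_{f(p)},\theta_n(\Delta_n))<2^{-n}.\]
We start with a single letter of size $1$ and no moves.

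\medskip\noindent\emph{Letters.}
Given $\AL_n$, apply \eqref{Sums} to the connecting maps on the torsion of $\Gamma_n$ and on $\Gamma_n'$. Let $w$ consist of a sample and one extra copy of $a$ for each resulting $g_j$. Let $\varepsilon=2^{-n-3}$.

We claim there is $\eta>0$ with the following property. If $y\in\Delta_n$, $c\in\Gamma_n^*$, $\ell=c(u)$ is large enough and $\|c/\ell-r_n(y)\|<\eta$, then some word $w'\supseteq w$ has
\[[w']=c\qquad\text{and}\qquad\|\mathrm{tr}_{w'}-\theta_n(y)\|<3\varepsilon.\]
Indeed, start with $w$ and $\lfloor(1-\varepsilon)\ell y_v/|b_v|\rfloor$ copies of each $b_v$, where the $y_v$ are barycentric coordinates. The class still missing is $\varepsilon\ell r_n(y)$, up to an error of $\eta\ell+O(1)$. As the classes of letters generate $\Gamma_n^*$, the semigroup they generate contains every lattice point in some translate of $\mathcal{C}$. By \eqref{Interior}, the missing class lies in this translate once $\eta$ is small and $\ell$ is large. This proves the claim.

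The maps $r_n$ and $r_{n+1}(\cdot)|_{\Gamma_n}$ agree on the image of $T(A)$. Replacing $\Delta_{n+1}$ by a later simplex, we may thus assume they differ by less than $\eta/2$ on $\Delta_{n+1}$. Take a large $\ell$ with $\ell r_{n+1}(v)\in\Gamma_{n+1}^*$ for all vertices $v$, and a basis $(e_i)$ of $\Gamma_{n+1}^*$. For each $v$, introduce a letter $b_v$ of class $\ell r_{n+1}(v)$ and letters of classes $\ell r_{n+1}(v)\pm e_i$. These classes generate $\Gamma_{n+1}^*$ and satisfy \eqref{Interior}. Define $f$ on these letters by applying the claim to the restrictions of their classes to $\Gamma_n$, with $y$ the image of $v$.

\medskip\noindent\emph{Moves.}
Take a basis for the kernel of the new class map. Write each basis element as a difference $V-U$ of sums of letters, and introduce a move
\[U+ka'\rightarrow V+ka',\]
for large $k$. This gives \eqref{Exact}. To define $f$ along this move, note that $f(U)$ and $f(V)$ have the same class. By \eqref{Exact} for $\AL_n$, once their parts are slid to letters they differ by an integer combination of moves. As $f(a')$ contains every letter, we can perform these moves in turn, borrowing letters from a number of copies of $f(a')$ that does not depend on $k$. We end with a word isomorphic to $f(V+ka')$, and use this isomorphism to define the second partition of the new move.

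Over $Q_{n+1}$, let the extra copies of $a$ in $w\subseteq f(a')$ vary by the $g_j$. For large $\ell$ and $k$, all the words over $Q_{n+1}$ and along the moves have traces within $\varepsilon$ of $\mathrm{tr}_{f(a')}$, and contain an untouched sample. So \eqref{Traces} and \eqref{Sampled} hold.

\medskip\noindent\emph{K-theory.}
By \eqref{KMap}, the only component of $\Gamma_n\rightarrow\Gamma_{n+1}$ not yet realised is the one from the free part to the torsion. As the classes of letters generate $\Gamma_n^*$, it has the form $r\mapsto\sum_br(b)\alpha_b$, for some $\alpha_b\in H^2(Q_{n+1})$. We realise it by tensoring one copy of each $b$ in $f(a')$ with a line bundle of Chern class $\alpha_b$. So $B=\varinjlim B_n$ has the right K-groups. It has the right unit class because $B_0$ does.

Each stage consists of finite data subject to decidable conditions, so it can be found by a search. If $K_0(A)$ is torsion-free, we first replace each $\Gamma_n$ by its torsion-free quotient, and then no line bundles are needed.

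\medskip\noindent\emph{Traces.}
By \eqref{Traces}, $\theta_{n+1}(y)$ restricts to within $2^{-n}$ of $\theta_n(y)$. So we have a continuous affine map $\theta:T(A)\rightarrow T(B)$ given by $\theta(\tau)=\lim\theta_n(\tau_n)$, and
\[\|\theta(\tau)|_{B_n}-\theta_n(\tau_n)\|\leq2^{1-n}.\]
It respects the pairings, as $\theta_n(y)(g)=r_n(y)(g)$ for $g\in\Gamma_n$. If $\theta(\tau)=\theta(\tau')$ then $\|\tau_n-\tau_n'\|_1\leq2^{2-n}$. The connecting maps are contractive, so $\tau=\tau'$.

Given $\omega\in T(B)$, \eqref{Traces} and convexity yield $y_n\in\Delta_n$ with $\|\omega|_{B_n}-\theta_n(y_n)\|\leq2^{-n}$. Pass to a subsequence along which the images of the $y_n$ converge in every $\Delta_m$, and let $\tau\in T(A)$ be the limit. Then $\omega$ and $\theta(\tau)$ differ by at most $2^{3-m}$ on $B_m$, for all $m$, so $\omega=\theta(\tau)$. Thus $\theta$ is an affine homeomorphism.
\end{proof}

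\begin{prp}\label{Razak}
There is a computable principal groupoid $G$ with a computable fixed unit $\infty$ such that $C^*(G\setminus\{\infty\})\cong\RJ$.
\end{prp}

\begin{proof}
Run the previous construction with $\Gamma_n=\Z$, $\Gamma_n'=0$ and $\Delta_n$ a point. At each stage, before choosing the moves, add a letter $\infty$ of size $1$ with $f(\infty)=\infty$, starting from the single letter of $\AL_0$. Then \eqref{Sampled} and \eqref{Traces} hold for all blocks other than $\infty$. So the limit has a fixed unit $\infty$ whose complement is minimal.

The corresponding ideal $J=\varinjlim J_n$ is simple, satisfies the UCT and has nuclear dimension at most $1$. Its unitisation has the K-theory of $\mathbb{C}$, so $J$ is KK-contractible. By \cite{EGLN}, such an algebra is isomorphic to $\RJ$ provided it has a unique tracial state and no unbounded traces.

For $n\geq1$, take a compactly supported $e_n:X(\AL_n)\setminus\{\infty\}\rightarrow[0,1]$ which is $1$ on the distinguished letter $a_n$. By \eqref{Traces}, $\mathrm{tr}_p(e_n)\geq1-2^{-n}$ for all blocks $p\neq\infty$ of $\AL_{n+1}$. So any densely defined lower semicontinuous trace $\tau$ satisfies
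\[(1-2^{-n})\|\tau|_{J_{n+1}}\|\leq\tau(e_n)\leq\|\tau|_{J_n}\|.\]
As $\tau(e_1)<\infty$, $\tau$ is bounded. If $\tau$ is a state then, on $J_n$, it is within $2^{-n}+1-\|\tau|_{J_{n+1}}\|$ of $\mathrm{tr}_{a_n}$. So $\tau=\lim\mathrm{tr}_{a_n}$. This limit exists and is non-zero, again by \eqref{Traces}.
\end{proof}

\subsection{Purely Infinite Algebras}

\begin{prp}\label{PurelyInfinite}
If $A$ is unital and computable with $T(A)=\emptyset$ then there is a computable minimal topologically principal amenable twisted groupoid whose C*-algebra satisfies the UCT and has the invariant of $A$.
\end{prp}

\begin{proof}
Let $\mathcal{G}$ be the usual groupoid of $\mathcal{O}_\infty$, restricted to the complement of one proper cylinder. It is computable, minimal, topologically principal and amenable. Its C*-algebra has $K_0=\Z$ and $K_1=0$, with each cylinder having class $1$ and the unit having class $0$.

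Take bouquets with $H^2(Q_n)=\Gamma_n$ and $H^3(Q_n)=\Gamma_n'$, starting from $Q_0=S^2$. The $n$th stage is $Q_n\times\mathcal{G}^{n+1}$. Take maps $g_j:Q_{n+1}\rightarrow Q_n$ realising the connecting maps as in \eqref{Sums}, and add constant maps onto a finite set which is $2^{-n}$-dense, for metrics making all earlier $g_j$ contractive. Take a cylinder in $\mathcal{G}^{(0)}$ for each $j$, pairwise disjoint. On unit spaces, send $(q,c,c')$ to $(g_j(q),c)$ if the last coordinate $c'$ lies in the $j$th cylinder, and otherwise send $q$ to the base point. Twist each stage by the pullback of the line bundle on $S^2\times\mathcal{G}^{(0)}$ which is the Hopf bundle over one cylinder and trivial elsewhere.

As before, the stages pull back to an increasing sequence of groupoids over the inverse limit, and their union is computable and amenable. It is minimal thanks to the constant maps. It is topologically principal because we can perturb each coordinate $c'$ within its piece of the partition so that it has trivial isotropy.

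The $n$th algebra is Morita equivalent to $C(Q_n)\otimes C^*(\mathcal{G})^{\otimes n+1}$, so it has $K_0=\Z\oplus\Gamma_n$ and $K_1=\Gamma_n'$. The connecting maps kill the summand $\Z$, because $[\mathcal{G}^{(0)}]=0$, and act by $\sum_jg_j^*$ on the rest. At stage $0$ the unit has class $[\text{Hopf}]-1=(0,u)$. Lastly, the limit contains a unital copy of $C^*(\mathcal{G})$, so it has no traces.
\end{proof}

\subsection{Finite Presentations}

\begin{thm}\label{Main}
For a unital classifiable C*-algebra $A$, the following are equivalent.
\begin{enumerate}
\item\label{Comp} $A$ is computable.
\item\label{Cartan} $A$ has a Cartan subalgebra whose twisted Weyl groupoid is finitely presented.
\item\label{Model} $A\cong C^*_r(G,\Sigma)$, for some finitely presented $(G,\Sigma)$.
\end{enumerate}
If $A$ is stably finite then the groupoid in \eqref{Cartan} can be taken to be principal. If, moreover, $K_0(A)$ is torsion-free then it can also be taken to be untwisted.
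\end{thm}

\begin{proof}\
\begin{itemize}
\item[\eqref{Comp}$\Rightarrow$\eqref{Cartan}] Take $(G,\Sigma)$ from Proposition \ref{Finite} or \ref{PurelyInfinite} and $H$ from Proposition \ref{ZClock}. By Corollary \ref{Higman}, $(G,\Sigma)\times H^4$ is finitely presented. Its C*-algebra $C^*_r(G,\Sigma)\otimes\JS^{\otimes4}$ is classifiable with the invariant of $A$, so it is isomorphic to $A$. The groupoid is topologically principal, so it is the twisted Weyl groupoid of a Cartan subalgebra \cite{Renault}. It is principal or untwisted whenever $(G,\Sigma)$ is.
\item[\eqref{Cartan}$\Rightarrow$\eqref{Model}] This is Renault's reconstruction theorem \cite{Renault}.
\item[\eqref{Model}$\Rightarrow$\eqref{Comp}] This is Proposition \ref{Necessity}.\qedhere
\end{itemize}
\end{proof}

\begin{thm}\label{ZW}\
\begin{enumerate}
\item $\JS$ is the C*-algebra of a principal groupoid which has a polyhedral presentation with two generators and their commutator as the only relator.
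\item $\RJ$ is the C*-algebra of a finitely presented principal groupoid restricted to an open invariant set, namely the tilings whose root tile avoids a given subpolyhedron.
\end{enumerate}
\end{thm}

\begin{proof}\
\begin{itemize}
\item[(1)] Apply Theorem \ref{Simulation} to the trivial presentation and two copies of the clock $H$ from Proposition \ref{ZClock}, noting that $\JS\otimes\JS\cong\JS$.
\item[(2)] Take $G$ from Proposition \ref{Razak}, translated so that $\infty$ is the origin. In the presentation of $G\times H^4$ from Corollary \ref{Higman}, the coordinates of the unit of $G$ are, up to scale, among the coordinates of the root tile. Their vanishing defines a subpolyhedron. The tilings avoiding it give $(G\setminus\{\infty\})\times H^4$, whose C*-algebra is $\RJ\otimes\JS^{\otimes4}\cong\RJ$.\qedhere
\end{itemize}
\end{proof}

So the points of our model for $\JS$ are the tilings of planes, half-planes and quadrants that obey finitely many PL matching rules. Its arrows just move the origin.

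\begin{cor}\label{Undecidable}
No algorithm decides whether the C*-algebra of a polyhedral presentation is strongly self-absorbing, even among presentations of minimal principal untwisted models of $\JS$ and $M_2(\JS)$.
\end{cor}

\begin{proof}
Given a Turing machine, let $\Gamma_n=\Z$, $\Gamma_n'=0$ and let $\Delta_n$ be a point. Let the $n$th connecting map be multiplication by $2$ if the machine halts at exactly the $n$th step, and the identity otherwise. Proposition \ref{Finite} and Corollary \ref{Higman} are uniform, so we can compute a polyhedral presentation from the machine. Its C*-algebra is $M_2(\JS)$ if the machine halts and $\JS$ otherwise. Only the latter is isomorphic to its tensor square, and it is strongly self-absorbing.
\end{proof}

\end{document}
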